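\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks[1]

\begin{document}
\title[Non-uniqueness for the periodic cubic NLS]{Non-uniqueness up to the logarithmic threshold\\ for the cubic Schr\"odinger equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

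\begin{abstract}
We locate the regularity at which the cubic nonlinear Schr\"odinger equation on the square torus ceases to determine its solutions. The Cauchy problem is locally well-posed in the Sobolev space with weight $(\log|\xi|)^{1/2}$. We prove that uniqueness fails once this weight is divided by a fixed power of $\log\log|\xi|$. For a dense set of data of small mass there is a continuum of solutions, each of which conserves mass, lies in $L^4_{t,x}$ and is a strong limit of smooth solutions. The proof embeds in the equation an infinite chain of unstable waves of the continuous resonant equation, each of which triggers the next.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{align}\label{eq}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=\mu|u|^2u,\\
u(0,\cdot)=\phi,
\end{array}\right.
\end{align}
where $x\in\T^2=(\R/2\pi\Z)^2$ and $\mu=\pm1$. The equation conserves mass and energy, and $L^2$ is its scaling critical space. It is well-posed in $H^s$ for every $s>0$, but the Strichartz estimate at $s=0$ loses a logarithm. We ask whether this loss only obstructs the iteration method or destroys uniqueness and continuity, and if so, at which regularity.

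For $a\ge0$ let $H_a$ be the space with norm
\[
\|\phi\|_{H_a}=\|w_a\widehat\phi\,\|_{\ell^2(\Z^2)},\qquad
w_a(\xi)=\frac{(\log(20+|\xi|))^{1/2}}{(\log\log(20+|\xi|))^{a}}.
\]
Each $H_a$ contains $H^s$ for all $s>0$. It is contained in the space with weight $(\log(20+|\xi|))^{\alpha}$ for all $\alpha<\frac12$.

\subsubsection*{Well-posedness}
Local well-posedness in $H^s$, $s>0$, is due to Bourgain \cite{bo}. Herr and Kwak found the sharp $L^4$ Strichartz estimate and proved global well-posedness for $s>0$, first for small mass \cite{hk1}, and then for all defocusing data and for focusing data below the ground state \cite{hk2}. A short argument based on their estimate gives the following statement. We include it because it shows how far non-uniqueness can possibly extend. The space $Y_0$ is defined in Section 2.

\begin{thm}\label{wp}
For every $M>0$ there is $T>0$ such that \eqref{eq} has a unique solution in $C([0,T];H_0)\cap Y_0([0,T])$ whenever $\|\phi\|_{H_0}\le M$. The solution depends on $\phi$ in a Lipschitz way.
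\end{thm}

\subsubsection*{Ill-posedness}
Kishimoto \cite{ki} showed that the flow is not $C^3$ at the origin of $L^2$. Herr and Kwak \cite[Corollary 1.6]{hk2} showed that it is not locally uniformly continuous in $L^2$. They used Gaussian data on a dilated lattice, whose phase rotates at a logarithmically large rate. This is the closest earlier work. These results do not exclude a continuous flow. Non-uniqueness for the periodic cubic equation in one dimension was found by Christ \cite{ch}, for generalized solutions of negative regularity.

We use a much more restrictive notion of solution. Set
\[
\mathcal X=C([0,T];H_a)\cap L^4([0,T]\times\T^2).
\]
Let $\mathcal S(\phi)$ be the set of all $u$ with $u(0)=\phi$ which are limits in $\mathcal X$ of smooth solutions. Every such $u$ solves \eqref{eq} in the sense of distributions and conserves mass. Our main result is as follows.

\begin{thm}\label{ill}
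There are absolute constants $a,\delta,T>0$ with the following property, for either sign of $\mu$. For a dense set of $\phi$ in $\{\phi\in H_a:\|\phi\|_{L^2}<\delta\}$, and for every $0<T'\le T$, the elements of $\mathcal S(\phi)$ have a continuum of different restrictions to $[0,T']$.
\end{thm}

Hence the smooth flow has no continuous extension to a neighborhood of the origin in $H_a$, even with values in $\mathcal D'((0,T')\times\T^2)$. In particular, \eqref{eq} is locally well-posed in the sense of Hadamard for the weight $(\log(20+|\xi|))^\alpha$, $0\le\alpha\le\frac12$, only when $\alpha=\frac12$. Our constant $a$ is large, and we do not know what happens for small positive $a$.

Let us describe the proof. A wave of norm $r$ spread over $N\times N$ lattice points follows the continuous resonant equation of Faou, Germain and Hani \cite{fgh} at the rate $\la\sim r^2L$, where $L=\log N$. This rate can be large when the $H_a$ norm is small. We take an unstable wave of that equation and couple its unstable mode to two single frequencies, called ports. We then join infinitely many such cells at their ports. A perturbation of the $K$th cell decides in which direction the $(K-1)$th cell leaves its equilibrium, and so on, in a total time which is bounded independently of $K$. The idea of an error descending through infinitely many scales in finite time goes back to Lorenz \cite{lo}. Cascades from infinite frequency are used for non-uniqueness in \cite{ch} and by Coiculescu and Palasek \cite{cp}. The use of large dilations to isolate resonant rectangles comes from \cite{ckstt}.

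Two difficulties arise near the threshold. First, all parts of a cell must have norm about $L^{-1/2}$. The coupling between cells then has relative size about $L^{-2}$, whereas the continuous equation is accurate only to order $L^{-1}$. We overcome this by placing the signal and the main errors in different symmetry classes, and by showing that there is no exponential instability in the class of the errors. Second, the dilations have to be polynomial in $N$, so the cells must be joined quantitatively.

\subsubsection*{Organization of the paper}
Section 2 fixes notation and lists the results that we quote. Section 3 contains bilinear estimates, and Section 4 the proof of Theorem \ref{wp}. Cells are introduced in Section 5, embedded in \eqref{eq} in Section 6 and arranged in chains in Section 7. Theorem \ref{ill} is proved in Section 8.

\section{Notations and Preliminaries}

The torus carries its probability measure. We write $\|\cdot\|$ for $L^2$ and $\ell^2$ norms, and $\langle f,g\rangle=\int f\bar g$. The sharp Fourier projection to $S\subset\Z^2$ is $P_S$. By the \emph{coefficients} of $u(t,x)$ we mean $c(t,\xi)=e^{it|\xi|^2}\widehat u(t,\xi)$. For an interval $I$ and right continuous coefficients, let
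\[
\|u\|_{Y(I)}^2=\sum_\xi\Big(\sup_{t\in I}|c(t,\xi)|^2+\sup_{t_0<t_1<\cdots}\sum_j|c(t_{j+1},\xi)-c(t_j,\xi)|^2\Big),
\]
where $t_j\in I$. We put $\|u\|_{Y_a(I)}=\|w_a(D)u\|_{Y(I)}$.

\begin{lem}[Section 2 of \cite{htt}, Proposition 2.20 of \cite{hhk}]\label{Y}
Let $t_0=\inf I$. Then
\[
\Big\|\int_{t_0}^te^{i(t-t')\Delta}G\,dt'\Big\|_{Y(I)}\lesssim\sup_{\|v\|_{Y(I)}\le1}\Big|\int_{I\times\T^2}G\bar v\Big|\lesssim\|G\|_{L^1_tL^2_x}.
\]
If $e^{it\Delta}P_S:L^2\to L^4(I\times\T^2)$ has norm at most $M$, then $\|P_Su\|_{L^4}\lesssim M\|u\|_{Y(I)}$. If the same holds for $S'$, and $\|e^{it\Delta}P_S\phi\,e^{it\Delta}P_{S'}\psi\|_{L^2(I\times\T^2)}\lesssim\|\phi\|\|\psi\|$, then
\[
\|P_Su\,P_{S'}v\|_{L^2(I\times\T^2)}\lesssim\log^2(2+M)\|u\|_{Y(I)}\|v\|_{Y(I)}.
\]
\end{lem}

\begin{lem}[Theorem 1.2 of \cite{hk1}]\label{HK}
If $S\subset\Z^2$ is finite and $|I|\le2\pi$, then
\[
\|e^{it\Delta}P_S\phi\|_{L^4(I\times\T^2)}\lesssim(1+|I|\log\#S)^{1/4}\|\phi\|.
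\]
\end{lem}

Take $I=[0,2\pi]$. By duality and H\"older's inequality, sequences $f_j$ supported in $S$ satisfy
\begin{equation}\label{rect}
\Big\|\sum_{\eta\cdot\zeta=0}|f_1(\xi+\eta)f_2(\xi+\eta+\zeta)f_3(\xi+\zeta)|\Big\|_{\ell^2_\xi}\lesssim\log(2+\#S)\prod_{j=1}^3\|f_j\|.
\end{equation}

Let $E_n\subset L^2(\R^2)$ be the eigenspace of $-\Delta+|x|^2$ with eigenvalue $2n+2$, and let $\Pi_n$ be the projection onto it. For functions $G_j$ on $\R^2$, $s\in\R^2$ and $\omega\in S^1$, set
\begin{equation}\label{Phi}
\Phi(s,\omega)(x)=G_1(x+s_1\omega)\,\overline{G_2}(x+s_1\omega+s_2\omega^\perp)\,G_3(x+s_2\omega^\perp).
\end{equation}

\begin{lem}[\cite{fgh}, and Lemma 2.3 of \cite{ght}]\label{CR}
For a suitable absolute constant $c_0>0$, the operator $\cT(G_1,G_2,G_3)=c_0\int_{S^1}\int_{\R^2}\Phi\,ds\,d\omega$ is bounded from $(L^2)^3$ to $L^2$, and
\[
\cT(G_1,G_2,G_3)=8\pi\sum_{n_1-n_2+n_3=n}\Pi_n\big(\Pi_{n_1}G_1\,\overline{\Pi_{n_2}G_2}\,\Pi_{n_3}G_3\big).
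\]
\end{lem}

We abbreviate $\cT(G,G,G)$ to $\cT(G)$, and likewise for other trilinear maps.

\section{Bilinear Estimates}

\begin{prop}\label{bil}
Let $|I|\le1$, $R\ge2$ and $\|u\|_{Y(I)}=\|v\|_{Y(I)}=1$. Then
\begin{align}
\|u\,P_{\le R}v\|_{L^2(I\times\T^2)}&\lesssim\min\big((1+|I|\log R)^{1/2},\,|I|^{1/2}R\big),\label{b1}\\
\|P_{>R^8}u\,P_{\le R}v\|_{L^2(I\times\T^2)}&\lesssim\log^2(2+\log R).\label{b2}
\end{align}
\end{prop}

\begin{proof}
By orthogonality we may replace $u$ by $P_Su$, where $S$ is a square of side $R$. Then \eqref{b1} follows from Lemmas \ref{Y} and \ref{HK} and from Bernstein's inequality.

For \eqref{b2} we may assume that $R$ is large. By Lemma \ref{Y} it is enough to prove a lossless bound for free waves on $[0,2\pi]$. The square of the norm is then a sum over $\xi,\xi+\eta\in S$ and $|\xi'|,|\xi'+\eta|\le R$ with $\eta\cdot(\xi-\xi')=0$. The center $\xi_S$ of $S$ satisfies $|\eta\cdot\xi_S|\lesssim R^2$. Two independent vectors $\eta$ would give $|\xi_S|\lesssim R^3$ by Cramer's rule, so all $\eta$ lie on one line. Therefore each of the pairs $(\xi,\xi'+\eta)$ and $(\xi+\eta,\xi')$ leaves at most two choices of $\eta$. The Cauchy--Schwarz inequality finishes the proof.
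\end{proof}

Let $R\ge3$, $|I|\le1/\log R$ and $\|v\|_{Y^R}=\|v\|_{Y(I)}+R^{-1}\|\nabla v\|_{Y(I)}$. Summing \eqref{b1} over the dyadic frequencies of $v$ above $R$, we get $\|uv\|_{L^2}\lesssim\|u\|_{Y(I)}\|v\|_{Y^R}$. Hence
\begin{equation}\label{short}
\Big\|\int_{t_0}^te^{i(t-t')\Delta}(u_1\overline{u_2}u_3)\,dt'\Big\|_{Y(I)}\lesssim\|u_i\|_{Y(I)}\prod_{j\ne i}\|u_j\|_{Y^R},\qquad i=1,2,3.
\end{equation}

\section{Proof of Theorem \ref{wp}}

Let $Q_0=P_{\le2}$, and for $j\ge1$ let $Q_j$ project to $2^{2^{j-1}}<|\xi|\le2^{2^j}$. There $w_0\sim2^{j/2}$. For $j\le i$, let $B_T(i,j)$ be the norm of $(u,v)\mapsto Q_iu\,Q_jv$ from $Y([0,T])^2$ to $L^2$. By Proposition \ref{bil} it is $O(T^{1/2}2^{2^j})$ and $O(1+T^{1/2}2^{j/2})$. It is also $O(1+j^2)$ when $i\ge j+4$. Using the first bound for small $j$ and the other two for large $j$, we find
\[
B_T:=\sup_i\sum_{j\le i}2^{-j/2}B_T(i,j)\to0\qquad(T\to0).
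\]

Consider $\int u_1\overline{u_2}u_3\overline{w_0(D)v}$ and decompose the four factors by $Q_j$. Order the indices as $j_1\ge j_2\ge j_3\ge j_4$. The integral vanishes unless $j_1-j_2\le3$. So the weight of $v$ divided by the weights of the $u_i$ is $O(2^{-(j_3+j_4)/2})$, whichever index belongs to $v$. We pair $j_1$ with $j_3$ and $j_2$ with $j_4$, sum in $j_3,j_4$, and apply Cauchy--Schwarz in $j_1$. By Lemma \ref{Y},
\[
\Big\|\int_0^te^{i(t-t')\Delta}(u_1\overline{u_2}u_3)\,dt'\Big\|_{Y_0([0,T])}\lesssim B_T^2\prod_{j=1}^3\|u_j\|_{Y_0([0,T])}.
\]
For small $T=T(M)$, the Duhamel map is thus a contraction on a ball of radius $CM$ in $C([0,T];H_0)\cap Y_0$. The same estimate gives Lipschitz dependence and, on shorter intervals, uniqueness. \qed

\section{Resonant Cells}

From now on $\mu=1$. The other sign is treated at the end of Section 8. The constants $\delta$ and $T\le1$ are small and absolute.

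Let $N$ be large and $L=\log N$. Put $m_0=\lceil N^5\rceil$, $m_1=\lceil N^{11}\rceil$, $m_2=2m_1$ and
\[
\BB=\Z\cap[-N^2,N^2],\qquad \Lambda=(\BB\cup\{m_1,m_2\})\times(\BB\cup\{m_0\}).
\]
The points $\pp_j=(m_j,m_0)$, $j=1,2$, are the \emph{ports}. A function $v$ on $\Lambda$ consists of a core, a row, two columns and two port values:
\[
V=v|_{\BB^2},\quad f=v(\cdot,m_0)|_\BB,\quad g_j=v(m_j,\cdot)|_\BB,\quad p=v(\pp_1),\quad q=v(\pp_2).
\]
We extend $v$ by zero and define
\[
\cR(v)(\xi)=-|v(\xi)|^2v(\xi)+\sum_{\eta\cdot\zeta=0,\ \eta,\zeta\ne0}v(\xi+\eta)\bar v(\xi+\eta+\zeta)v(\xi+\zeta).
\]
Let $\cO$ denote the part of this sum in which $\eta,\zeta$ are not parallel to the axes.

Suppose that three points of $\Lambda$ contribute to $\cO$. Then $\eta_1\zeta_1=-\eta_2\zeta_2\ne0$. Since $|\eta_2\zeta_2|<m_1/2$, the three abscissae lie in $\BB$. Then $|\eta_2\zeta_2|\le4N^4$, so the ordinates lie in $\BB$ too. Regarding $v$ as a matrix, we obtain
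\begin{equation}\label{Rform}
\cR(v)=\cO(V)+2vv^*v-2(\rho_1+\rho_2)v+|v|^2v.
\end{equation}
Here $\rho_1(x)=\sum_y|v(x,y)|^2$, $\rho_2(y)=\sum_x|v(x,y)|^2$, and the last two products are pointwise. All terms except $\cO(V)$ are bounded trilinear maps on $\ell^2$. At the ports,
\begin{equation}\label{J}
J_j(v):=(\cR(v)+|v|^2v)(\pp_j)=2\langle f\otimes g_j,V\rangle+2\langle g_j,g_{3-j}\rangle v(\pp_{3-j}).
\end{equation}
We also note that $\langle\cR(v),v\rangle$ is real.

A \emph{cell} is a $C^1$ function $v:[0,T]\to\mathbb C^\Lambda$ such that $i\partial_tv=\cR(v)$ on $\Lambda\setminus\{\pp_1,\pp_2\}$. Put $\varpi(x,y)=1+(|x|1_\BB(x)+|y|1_\BB(y))/N$. Let $S_1$ translate by one the abscissae of size $O(N^2)$ and fix $m_1,m_2$. Define $S_2$ in the same way for the ordinates.

\begin{lem}\label{reg}
Let $v$ be a cell with $\sup_t\|v\|\le\varrho\le2\delta$ and $\|\varpi^{10}v(0)\|\le1$. Then
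\begin{gather}
\|\varpi^{10}v(t)\|\lesssim e^{CL\varrho^2t}(\|\varpi^{10}v(0)\|+\varrho),\notag\\
\|1_{\Z^2\setminus\Lambda}\cR(v(t))\|_{\ell^1}\le N^{-3},\label{leak}\\
\|(S_j-1)v(t)\|\lesssim e^{CL\varrho^2t}(\|(S_j-1)v(0)\|+N^{-3}).\notag
\end{gather}
\end{lem}

\begin{proof}
For a rectangle in $\Lambda$, the value of $\varpi$ at one vertex is at most the sum of its values at the other three. At the ports $\varpi=1$. So the first bound follows from \eqref{rect} and Gronwall's inequality. For small $\delta$ it gives $\|\varpi^{10}v\|\lesssim N^{1/2}$.

Only $\cO(V)$ has values outside $\Lambda$, and these require a factor at a point where $\varpi\ge N/3$. As $\#\Lambda\lesssim N^4$, their $\ell^1$ norm is $O(N^6N^{-10}N^{1/2})$. This proves \eqref{leak}.

Formula \eqref{Rform} also holds for $S_jv$, and it shows that $\cR(S_jv)=S_j\cR(v)$. Moreover $(S_j-1)v$ vanishes at the ports. The last bound now follows from \eqref{rect}, \eqref{leak} and Gronwall's inequality.
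\end{proof}

We identify a sequence $V$ on $\Z^2$ with the step function equal to $NV(\xi)$ on $N^{-1}(\xi+[-\frac12,\frac12)^2)$. This is an isometry into $L^2(\R^2)$. For $F\in E_2$, let $F_N$ be its orthogonal projection to the sequences supported in $\BB^2$. Then $\|F_N-F\|\lesssim N^{-1}\|F\|$. Set
\[
c_*=3/(\pi^2c_0),\qquad \cT_N=(c_*L)^{-1}\cO.
\]
By \eqref{rect}, $\cT_N$ is uniformly bounded on sequences supported in $\BB^2$. The next lemma is an $L^2$ version of the lattice point asymptotics in \cite{fgh}. We need the logarithmic dependence on $M$.

\begin{lem}\label{limit}
Let $2\le M\le N^{1/10}$. Suppose that two of $G_1,G_2,G_3$ have the form $F_N$ with $F\in E_2$, $\|F\|\le1$. Suppose that the third is a step function $G$ with
\[
\|G\|\le1,\qquad\|\langle x\rangle^{10}G\|\le M,\qquad\|G(\cdot+y)-G\|\le M(|y|+N^{-1}).
\]
Then $\|\cT_N(G_1,G_2,G_3)-\cT(G_1,G_2,G_3)\|\lesssim L^{-1}\log M$.
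\end{lem}

\begin{proof}
Write $\eta=me$, $\zeta=ne^\perp$, where $e$ runs over the primitive vectors off the axes, modulo sign. With $h=|e|/N$ and $\Phi$ as in \eqref{Phi},
\[
\cO=\sum_e\cO_e,\qquad\cO_e=|e|^{-2}h^2\sum_{m,n\ne0}\Phi\big((mh,nh),e/|e|\big).
\]
The sum of $|F_N|$ over a progression in $\R^2$ with step of length $h$ is $O(1+h^{-1})$. Also, the two rapidly decreasing factors are evaluated at distance at least $h$ from each other. Hence, as an operator on $G$, $\cO_e$ has row and column sums $O(N^{-2}(1+h^{-1})^2\langle h\rangle^{-3})$. Schur's test gives $\|\cO_e\|\lesssim|e|^{-2}\langle h\rangle^{-1}$. So the vectors outside the range $M^4\le|e|\le N/M^2$ contribute $O(\log M)$.

One of the three points in \eqref{Phi} has modulus at least $|s|/2$, so $\|\Phi(s,\omega)\|\lesssim M\langle s\rangle^{-10}$. If $(s,\omega)$ moves by $\epsilon\lesssim1$, then $\Phi$ changes by $O(M\langle s\rangle(\epsilon+N^{-1}))$ in $L^2$. By taking a geometric mean, the change is also $O(M\langle s\rangle^{-4}(\epsilon+N^{-1})^{1/2})$. Thus $\Psi(\omega)=\int\Phi\,ds$ satisfies
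\[
\|\Psi(\omega)\|\lesssim M,\qquad\|\Psi(\omega)-\Psi(\omega')\|\lesssim M(|\omega-\omega'|+N^{-1})^{1/2},
\]
and $\cO_e=|e|^{-2}(\Psi(e/|e|)+O(Mh^{1/2}))$ for $h\le1$. These errors sum to $O(1)$ over our range.

A sector of a disc of radius $R$ contains $6\pi^{-2}(\text{area})+O(R\log R)$ primitive vectors. Dividing the circle into about $R^{1/2}$ arcs, we get
\[
\sum_{R<|e|\le2R}|e|^{-2}\Psi(e/|e|)=\frac{3\log2}{\pi^2}\int_{S^1}\Psi\,d\omega+O(MR^{-1/4}).
\]
We sum over dyadic $R$ between $M^4$ and $N/M^2$. Since $\cT$ is bounded, the result is $c_*L\,\cT+O(\log M)$.
\end{proof}

We now describe the instability. Let $A_0,A,A_2,B,B'$ be the products of $\pi^{-1/2}e^{-|x|^2/2}$ with
\[
1,\qquad1-|x|^2,\qquad1-2|x|^2+\tfrac12|x|^4,\qquad2x_1x_2,\qquad x_1^2-x_2^2,
\]
respectively. They are orthonormal. The functions $A,B,B'$ span $E_2$, $A_0$ spans $E_0$, and $A_2$ spans the radial part of $E_4$. From $\int_0^\infty s^ne^{-2s}ds=n!/2^{n+1}$ we find that
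\begin{equation}\label{numbers}
8\pi\int A^2G=2,\ 1,\ 1,\ 2,\ \tfrac54,\ 1\quad\text{for}\quad G=A^2,\ B^2,\ B'^2,\ A_0^2,\ A_2^2,\ A_0A_2.
\end{equation}
Thus $e^{i\pi/4}A$ is an equilibrium of
\begin{equation}\label{CReq}
i\partial_\si W=\cT(W)-2W.
\end{equation}
The linearization there is $\partial_\si d=\cL d$, with the bounded real linear operator
\[
\cL d=-2i(\cT(A,A,d)-d)+\cT(A,d,A).
\]
Let $1-P$ denote the average over the eight symmetries of the square. Then $P$ commutes with $\cL$, and $PA=0$, $PB=B$, $PB'=B'$.

\begin{lem}\label{lin}
If $d(-x)=d(x)$ and $\si\ge0$, then
\[
e^{\si\cL}d=e^\si\big(\re\langle d,B\rangle B+\re\langle d,B'\rangle B'\big)+O((1+\si)\|d\|).
\]
In particular the growth is at most linear when $Pd=0$. Furthermore, \eqref{CReq} has a solution $Z:\R\to E_2$ with $\|Z\|=1$ and
\[
Z(\si)=e^{i\pi/4}A+e^\si B+O(e^{2\si})\qquad(\si\to-\infty).
\]
The function $b=\langle Z,B\rangle$ has no zeros.
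\end{lem}

\begin{proof}
By Lemma \ref{CR}, $\cT(A,A,\cdot)$ is self-adjoint and preserves each $E_n$. The map $\cT(A,\cdot,A)$ sends $E_n$ to $E_{4-n}$ and vanishes for $n>4$. Both commute with rotations and reflections. So we can read off $\cL$ from \eqref{numbers}.

On $\mathbb CB$ and $\mathbb CB'$ the equation is $y'=\bar y$. On $\mathbb CA$ it is $y'=-2iy+2\bar y$, which is nilpotent. For $d=y_0A_0+y_2A_2$, the vector $(y_0,\bar y_2)$ evolves by the matrix
\[
\begin{pmatrix}-2i&1\\1&i/2\end{pmatrix},
\]
whose eigenvalues are $0$ and $-3i/2$. On the even functions orthogonal to these five, $\cT(A,\cdot,A)=0$ and $\cL$ is skew-adjoint. This proves the first assertion.

The complex span of $A$ and $B$ is the part of $E_2$ symmetric in $x_1,x_2$, so \eqref{CReq} preserves it. There the equilibrium has eigenvalues $1,-1,0,0$, and we take for $Z$ a branch of its unstable curve. The norm is conserved. Since $\mathbb CA$ is invariant, $b$ cannot vanish.
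\end{proof}

\section{Attaching a Cell}

Multiplication by $e^{2it\|u\|^2}$ replaces the nonlinearity in \eqref{eq} by $(|u|^2-2\|u\|^2)u$. We work with this equation, and allow a force at one frequency $\xi_*$. In terms of coefficients,
\begin{equation}\label{forced}
i\partial_tc=\cN(c)+F(t)1_{\xi_*},
\end{equation}
where
\[
\cN(c)(\xi)=-|c(\xi)|^2c(\xi)+\sum_{\eta,\zeta\ne0}e^{2it\eta\cdot\zeta}c(\xi+\eta)\bar c(\xi+\eta+\zeta)c(\xi+\zeta).
\]
All forces are continuous and satisfy $|F|\le\delta$.

\begin{lem}\label{apriori}
Suppose that $\|\phi\|\le\delta$, and that $\xi_*$ and the spectrum of $\phi$ lie in $|\xi|\le R$, where $R\ge3$. Then the solution $u$ of \eqref{forced} with datum $\phi$ exists on $[0,1]$ and is smooth in $x$. It satisfies $\|u(t)\|\le2\delta$, and $\|u\|_{Y^R}\lesssim\delta$ on every interval of length at most $1/\log R$.
\end{lem}

\begin{proof}
The norm $\|u\|$ grows at rate at most $\delta$. The energy changes at rate $O(\delta^2R^2+\delta\|u\|_{L^3}^3)$. By the Gagliardo--Nirenberg inequality, $\|u\|_{H^1}\lesssim\delta R$. Higher regularity persists by the argument of \cite{bg}. Finally, \eqref{short} and the Leibniz rule show that Picard iteration converges in a ball of radius $O(\delta)$ in $Y^R$.
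\end{proof}

Identify $\Z^2$ with $\Z[i]$. Given $|\xi_*|\le N$, define the similarity
\[
\iota\xi=\xi_*+z(\xi-\pp_1),\qquad z=n^2+in,\quad n=\lceil N^{70}\rceil.
\]
Then $N^{139}\le|\iota\xi|\le N^{152}$ on $\Lambda\setminus\{\pp_1\}$. We write $\iota_*v$ for the function with coefficient $v(\xi)$ at $\iota\xi$ for $\xi\in\Lambda\setminus\{\pp_1\}$, and with no other coefficients.

\begin{prop}\label{glue}
Let $N$ be large, and let $\xi_*$ and the spectrum of $\phi$ lie in $|\xi|\le N$. Let $\psi\in\mathbb C^\Lambda$ vanish at the ports, with $\|\varpi^{10}\psi\|\le1$ and $\|\phi\|+\|\psi\|\le\delta$. Let $u$ be the solution with datum $\phi+\iota_*\psi$ and force $F$ at $\iota\pp_2$.

Then there is a cell $v$ with $v(0)=\psi$, $\|v\|\le2\delta$ and $|J_1(v)|\le\delta$ for which the following holds. If $u'$ is the solution with datum $\phi$ and force $J_1(v)$ at $\xi_*$, and $c'$ denotes its coefficients, then
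\begin{equation}\label{couple}
p=c'(\xi_*),\qquad i\partial_tq=J_2(v)-|q|^2q+F.
\end{equation}
Moreover $e=u-u'-\iota_*v$ satisfies
\[
\|e\|_{Y([0,T])}\le N^{-2},\qquad\|\nabla e\|_{Y([0,T])}\le N^{153}.
\]
\end{prop}

\begin{proof}
The equation for $u'$, the cell equation and \eqref{couple} form a closed system, which is locally solvable with $u'\in H^2$. Since $\langle\cR(v),v\rangle$ is real, only $F$ changes the quantity $\|u'\|^2+\|\iota_*v\|^2$. It therefore stays below $4\delta^2$. Hence $\|v\|\le2\delta$ and $|J_1(v)|\le C\delta^3\le\delta$. The bounds of Lemma \ref{apriori} continue the solution to $[0,T]$.

Let $R=N^{152}$, and divide $[0,T]$ into at most $152TL+1$ intervals $I$ of length at most $1/\log R$. On each of them, $u$, $u'$ and $\iota_*v$ are $O(\delta)$ in $Y^R$. For $\iota_*v$ this holds because its coefficients have time derivative $O(L\delta^3+\delta)$ in $\ell^2$. The bound for $\nabla e$ follows.

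Using the same letters for functions and their coefficients, we have
\begin{gather*}
i\partial_te=\cN(u)-\cN(u'+\iota_*v)+\cE,\\
\cE=\cN(u'+\iota_*v)-\cN(u')-J_1(v)1_{\xi_*}-\iota_*\cR(v).
\end{gather*}
We claim that the primitive of $\cE$ is $O(N^{-3})$ in $Y(I)$. By Lemma \ref{apriori}, $\|P_{>N^5}u'\|_{Y(I)}\lesssim N^{-4}$. So \eqref{short} allows us to replace $u'$ by $P_{\le N^5}u'$ in $\cE$.

The first two terms of $\cE$ are then a sum over $O(N^{30})$ triples
\[
\xi_j=\xi_*+\alpha_j+z\beta_j,\qquad|\alpha_j|\le2N^5,\quad\beta_j\in\Lambda-\pp_1,\quad\alpha_j\beta_j=0,
\]
with some $\beta_j\ne0$. The diagonal terms and the resonant triples in $\iota\Lambda$ cancel the last two terms of $\cE$, up to the error \eqref{leak}.

For any other triple, put $\alpha=\alpha_1-\alpha_2$ and $\alpha'=\alpha_3-\alpha_2$, and define $\beta,\beta'$ similarly. Both $(\alpha,\beta)$ and $(\alpha',\beta')$ are nonzero. The time frequency is $2\Omega$, where
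\[
\Omega=\alpha\cdot\alpha'+\re(zw)+|z|^2\beta\cdot\beta',\qquad w=\beta\overline{\alpha'}+\beta'\overline\alpha=O(N^{16}).
\]
If $\beta\cdot\beta'\ne0$, the last term dominates. If $\beta\cdot\beta'=0$ and $w\ne0$, then $\re(zw)$ is a nonzero multiple of $n$. In both cases $|\Omega|\ge n/2$.

The case $\beta\cdot\beta'=w=0$ does not occur. Indeed, $\beta=0$ would give $\alpha\ne0$ and so $\beta'=0$. Then all $\beta_j$ would be nonzero and all $\alpha_j$ zero, a contradiction. Thus $\beta\ne0$, and similarly $\beta'\ne0$. So the $\beta_j$ are distinct and at most one $\alpha_j$ is nonzero. If one were, $w$ would equal $\beta'\overline{\alpha_1}$, $-(\beta+\beta')\overline{\alpha_2}$ or $\beta\overline{\alpha_3}$, and would not vanish. Hence the triple is a resonant triple in $\iota\Lambda$.

Every coefficient of $u'$ and $v$ has time derivative $O(N)$, since $\|u'\|_{L^3}^3\lesssim N$. After an integration by parts, the primitive of each remaining term is $O(N/n)$ uniformly. Its total variation is $O(1)$, so its $Y(I)$ norm is $O((N/n)^{1/2})$. Summing over the triples proves the claim.

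By \eqref{short}, we now have
\[
\|e\|_{Y(I)}\le C\big(\|e(\inf I)\|+\delta^2\|e\|_{Y(I)}+N^{-3}\big).
\]
We absorb the middle term and iterate, starting from $e(0)=0$. If $T$ is a small absolute constant, the total loss is $O(N^{1/2})$.
\end{proof}

\section{Chains of Cells}

Let $b$ be as in Lemma \ref{lin}. The function $\nu\mapsto\int_\R e^{-(\nu+2i)\si}b(\si)\,d\si$ is holomorphic for $0<\re\nu<1$ and is not identically zero. So there are arbitrarily small $\theta\in(0,\frac1{20})$ such that
\[
\Theta:=\nu^{-1}\int_\R e^{-(\nu+2i)\si}b(\si)\,d\si\ne0,\qquad\nu=\theta(1-2i).
\]
We fix one, subject to a smallness condition in Lemma \ref{quiet}. Constants may now depend on $\theta$, and all indices $k$ are large. Define
\[
\log L_k=1.01^k,\qquad N_k=e^{L_k},\qquad\la_k=\theta^{-k},\qquad r_k^2=\frac{\la_k}{c_*L_k},
\]
and $\kappa_k=4r_kr_{k+1}^3\la_k^{-2}\sim L_k^{-2.015}$. Choose real numbers $\Delta_k,\chi_k$ with
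\begin{equation}\label{tune}
\kappa_k\theta^2e^{(1-2i)\Delta_k}e^{i(\chi_{k+1}-\chi_k)}\Theta=1.
\end{equation}
Set $t_k=\sum_{j\ge k}\Delta_j/\la_j$ and $\tau_k=\la_kt_k$. Since $\Delta_k=2.015\log L_k+O(1)$, we have
\[
t_k\downarrow0,\qquad 2\log L_k\le\tau_k\le2.2\log L_k.
\]

We can write $B_N=h_N\otimes h_N$ with a real odd sequence $h_N$ on $\BB$. For $|s|\le1$, let $\psi_k^s$ be the function on $\Lambda$, with $N=N_k$, given by
\[
V=r_ke^{i\chi_k+2i\tau_k}\big(e^{i\pi/4}A_N+se^{-\tau_k}B_N\big),\qquad f=g_1=g_2=r_kh_N,\qquad p=q=0.
\]
A \emph{chain} with seed $s$ is a family of cells $v^k$, $k_0-1\le k\le K$, with $N=N_k$ and $\|v^k\|\le2\delta$, which satisfies the following conditions. The data are $v^{k_0-1}(0)=0$ and $v^k(0)=\psi_k^{s_k}$ for $k\ge k_0$, where $s_K=s$ and $s_k=0$ for $k<K$. The port values satisfy
\begin{equation}\label{chain}
\begin{gathered}
|p_{k+1}-q_k|\le N_k^{-1}\quad(k<K),\\
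i\partial_tq_k=J_2(v^k)+J_1(v^{k+1})-|q_k|^2q_k\quad(k\le K),
\end{gathered}
\end{equation}
with $v^{K+1}=0$. All estimates below are uniform in $K$ and $s$ once $k_0$ is large.

A cell is determined by its datum and its port values. Hence $v^{k_0-1}$ vanishes off the ports, and $J_j(v^{k_0-1})=0$. Also, \eqref{Rform} is equivariant under the map which replaces $V(\xi)$, $f(x)$, $g_j(y)$ by $V(-\xi)$, $-f(-x)$, $-g_j(-y)$ and fixes the ports. So every core $V^k$ stays even, and the rows and columns stay odd. Put $\beta_k=r_k^{-1}\langle V^k,B\rangle$.

\begin{lem}\label{ports}
For $k\ge k_0$ we have $\|v^k\|\le3r_k$ and $|p_k|+|q_k|\lesssim r_{k-1}^3t+N_{k-1}^{-1}$ on $[0,T]$. For $t\le t_k$,
\[
\bar p_k+\bar q_k=2i\int_0^t\big(r_{k+1}^3\beta_{k+1}+2r_k^3\beta_k+r_{k-1}^3\beta_{k-1}\big)dt'+O\big(r_k^3\la_k^{-1}L_k^{-1/2}\big).
\]
\end{lem}

\begin{proof}
As long as $\|v^k\|\le3r_k$ for all $k\ge k_0$, we have $|J_j(v^k)|\lesssim r_k^3$. Then \eqref{chain} gives the bound on the ports. The mass of $v^k$ off the ports changes at rate $O(r_k^3(|p_k|+|q_k|))$. So $\|v^k\|=(2+o(1))r_k$, and the first assertion follows by continuity.

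By \eqref{Rform}, the row and columns of $v^k$ equal $r_kh_{N_k}+O(r_k^3t)$ in $\ell^2$. Thus \eqref{J} gives
\[
J_j(v^k)=2r_k^3\bar\beta_k+O(r_{k-1}^5t+N_{k-1}^{-1}).
\]
We insert this in the equations for $q_k$ and $q_{k-1}$. The resulting error is $O(r_{k-2}^5t_k^2+N_{k-2}^{-1})$. It is acceptable because $r_{k-2}\le L_k^{0.01}r_k$.
\end{proof}

In the $k$th cell we introduce
\[
\si=\la_k(t-t_k),\qquad W=r_k^{-1}e^{2i\si-i\chi_k}V^k,\qquad d=W-e^{i\pi/4}A_{N_k},
\]
and $y_k(\si)=\langle W,B\rangle$. Note that $|y_k|=|\beta_k|\le\min(3,\|Pd\|)$. We often drop the index $k$, and we write $\ep=L^{-1}\log L$.

The point of the next lemma is that the error $\ep$ enters the equation for $Pd$ only as a relative error.

\begin{lem}\label{deq}
Let $0\le\la t\le3\log L$ and $\varphi=-2ir\la^{-1}e^{2i\si-i\chi}(\bar p+\bar q)$. Then $|\varphi|\lesssim L^{-1.9}$, and $\partial_\si d=\cL d+\varphi B+\cE$ with
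\[
\|\cE\|\lesssim\ep+\|d\|^2,\qquad\|P\cE\|\lesssim(\ep+\|d\|)\|Pd\|+L^{-5/2}.
\]
The constant multiplying $\|d\|^2$ is independent of $\theta$.
\end{lem}

\begin{proof}
The bound on $\varphi$ follows from Lemma \ref{ports}. Lemma \ref{reg} with $\varrho=3r$ gives
\begin{equation}\label{smooth}
\|\varpi^{10}v\|+N\|(S_j-1)v\|\le L^Cr.
\end{equation}
By telescoping, $\rho_j\le2\|v\|\|(S_j-1)v\|\le L^C/N$ on $\BB$. Hence the last two terms of \eqref{Rform} are negligible on the core. Treating $f$ as a column vector and $g_j$ as row vectors, the restriction of $vv^*v$ to the core is
\[
VV^*V+ff^*V+V(g_1^*g_1+g_2^*g_2)+\bar p\,f\otimes g_1+\bar q\,f\otimes g_2.
\]
The last two terms contribute $\varphi B+O(\ep|\varphi|)$ to $\partial_\si W$. The first three are $O(r^3)$. If $V$ is replaced by $(1-P)V$, the first of them has all the symmetries of the square, and the other two vanish because $f,g_j$ are odd. So their projection by $P$ is $O(r^2\|PV\|)$. Using \eqref{leak} and $\la=c_*Lr^2$, we obtain
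\begin{equation}\label{Weq}
\partial_\si W=-i(\cT_N(W)-2W)+\varphi B+\cE_1,
\end{equation}
where $\|\cE_1\|\lesssim L^{-1}$ and $\|P\cE_1\|\lesssim L^{-1}\|Pd\|+L^{-5/2}$.

Now expand $\cT_N(W)-2W$ about $e^{i\pi/4}A_N$. Both $\cT_N$ and $\cT$ commute with the symmetries of the square. The constant term is $O(L^{-1})$ by Lemma \ref{limit}, and $P$ annihilates it. For the linear terms we apply Lemma \ref{limit} to $G/(\|G\|+L^{-3})$, with $G=d$ and with $G=Pd$. By \eqref{smooth} we may take $M=L^{C}$. So these terms contribute $\cL d$ with an error $O(\ep)$, whose projection by $P$ is $O(\ep\|Pd\|+L^{-3})$. The remaining terms are $O(\|d\|^2)$. They are symmetric when $Pd=0$, so their projection is $O(\|d\|\|Pd\|)$.
\end{proof}

\begin{lem}\label{quiet}
Let $\theta$ be small enough. For $-\tau_k\le\si\le0$ we have
\[
\varphi(\si)=\gamma_k(\si)+O\Big(L^{-2}\int_{-\tau_k}^\si\|Pd\|\,d\si'+L^{-2.4}\Big),
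\]
where
\[
\gamma_k(\si)=\kappa_ke^{2i\si-i\chi_k}\int_{-\tau_k}^\si\beta_{k+1}(t_k+\si'/\la_k)\,d\si'.
\]
\end{lem}

\begin{proof}
If $k=k_0$, then $\beta_{k-1}=0$. Otherwise, in the cell $k-1$ we have $d=0$ initially, and $\|\partial_\si d\|\le C_0\|d\|+C\ep$ with an absolute constant $C_0$. Since $\la_{k-1}t_k\le3\theta\log L_{k-1}$, Gronwall's inequality gives $|\beta_{k-1}|\le L_{k-1}^{-1/2}$ on $[0,t_k]$, provided $\theta\le1/(10C_0)$. The assertion now follows from Lemma \ref{ports}.
\end{proof}

The signal received by the $k$th cell is measured by
\[
x_k=s_k+\int_{-\tau_k}^0e^{-\si}\re\gamma_k\,d\si,\qquad I_k=|s_k|+\int_{-\tau_k}^0e^{-\si}|\gamma_k|\,d\si.
\]

\begin{lem}\label{fire}
Consider a sequence of chains, and in each an index $k\in[k_0,K]$. Suppose that $k\to\infty$, that $I_k$ stays bounded, and that $x_k\to x\ne0$. Then $|y_k(\si)|\lesssim\min(e^\si,1)$ along the sequence, and
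\[
y_k(\si)\to\operatorname{sgn}(x)\,b(\si+\log|x|)\qquad\text{for every }\si\in\R.
\]
\end{lem}

\begin{proof}
We first claim that there are $M\ge1$ and $\si_0<0$ such that, for large $k$,
\begin{equation}\label{boot}
\|Pd\|\le Me^\si,\qquad\|(1-P)d\|\le e^\si+L^{-1/2}\qquad(-\tau\le\si\le\si_0).
\end{equation}
This holds initially, since $d(-\tau)=s_ke^{-\tau}B_N$. Assume that it holds up to $\si$ with the right sides doubled. We use Duhamel's formula with Lemmas \ref{lin}, \ref{deq} and \ref{quiet}. Since $e^\tau L^{-2.4}\to0$ and $\tau L^{-1/2}\to0$, we get
\[
e^{-\si}\|Pd\|\lesssim I_k+M^2e^\si+o(1),\qquad\|(1-P)d\|\lesssim\tau^2\ep+M^2e^{2\si}.
\]
Taking $M$ large and then $\si_0$ very negative proves \eqref{boot} by continuity. This gives the bound on $y_k$.

We also have $|\gamma_k|\lesssim L^{-2}$. So the same formula and Lemma \ref{lin} show that, for each fixed $\si_1\le\si_0$,
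\begin{equation}\label{early}
d(\si_1)=xe^{\si_1}B+O(e^{2\si_1})+o(1).
\end{equation}
Let $Z_x(\si)=Z(\si+\log|x|)$, reflected in the first space variable if $x<0$. Put $e=W-(Z_x)_N$. By Lemma \ref{limit}, $(Z_x)_N$ solves \eqref{Weq} up to an error $O(\ep)$. We expand the difference of the two equations about $e^{i\pi/4}A_N$, as in Lemma \ref{deq}. On any fixed interval $[\si_1,\si_2]$ this gives
\[
\partial_\si e=\cL e+O(\min(e^\si,1)\|e\|)+o(1).
\]
Since $\|e^{\si\cL}\|\lesssim e^\si$ on even functions, Gronwall's inequality and \eqref{early} yield $\limsup\|e(\si_2)\|\le C(\si_2)e^{\si_1}$. Now let $\si_1\to-\infty$.
\end{proof}

\begin{prop}\label{sign}
If $k_0$ is large, every chain with seed $s=\pm1$ satisfies
\[
s\re\big(y_k(0)/b(0)\big)\ge\tfrac12\qquad(k_0\le k\le K).
\]
\end{prop}

\begin{proof}
The function $x\mapsto\re x^{\nu+2i}$ has the fixed point $1$, with derivative $\theta$. Choose $0<\eta<1$ so that it maps $U=[1-\eta,1+\eta]$ into the interior of $U$, and so that $|b(\log x)/b(0)-1|\le\frac14$ on $U$. Put
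\[
I_*=1+2|\Theta|^{-1}\int_\R e^{-\theta\si}\int_{-\infty}^\si|b(\si')|\,d\si'\,d\si<\infty.
\]
We prove by downward induction that $sx_k\in U$ and $I_k\le I_*$. For $k=K$ we have $sx_K=I_K=1$.

Suppose that the step from $k+1$ to $k$ fails for arbitrarily large $k$. Pass to a sequence of such chains along which $s$ is fixed and $sx_{k+1}\to x\in U$. The time variable of the cell $k$ is $\theta\si-\Delta_k$ when that of the cell $k+1$ is $\si$. By this substitution and \eqref{tune},
\[
\int_{-\tau_k}^0e^{-\si}\gamma_k\,d\si=\frac1\Theta\int_{-\tau_{k+1}}^{\Delta_k/\theta}e^{-\nu\si}\int_{-\tau_{k+1}}^\si e^{-2i\si'}y_{k+1}(\si')\,d\si'\,d\si.
\]
By Lemma \ref{fire} and dominated convergence, this tends to
\[
\frac s{\nu\Theta}\int_\R e^{-(\nu+2i)\si}b(\si+\log x)\,d\si=s\,x^{\nu+2i}.
\]
The same computation with absolute values gives $\limsup I_k\le\frac12x^\theta(I_*-1)<I_*$. Thus the step holds for large $k$, a contradiction.

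Finally, suppose that the conclusion fails for arbitrarily large $k$. Along a subsequence $s$ is fixed and $sx_k\to x\in U$. Then $sy_k(0)\to b(\log x)$ by Lemma \ref{fire}, contrary to the choice of $\eta$.
\end{proof}

\section{Ill-posedness}

\begin{proof}[Proof of Theorem \ref{ill}]
Define $a$ by $1.01^a=\theta^{-2}$. Then
\begin{equation}\label{weight}
\la_kr_k\sup_{|\xi|\le N_k^{200}}w_a(\xi)\lesssim\la_k^{3/2}(\log L_k)^{-a}=\theta^{k/2}.
\end{equation}
Let $\phi_0$ be a trigonometric polynomial with $\|\phi_0\|<\delta$. Take $k_0$ so large that its spectrum lies in $|\xi|\le N_{k_0-1}$ and $\|\phi_0\|+3\sum_{k\ge k_0}r_k<\delta$. For $k\ge k_0-1$, let $\iota_k$ be the similarity of Section 6 with $N=N_k$. We take $\xi_*=0$ for $k=k_0-1$, and $\xi_*=\iota_{k-1}\pp_2$ afterwards. This is allowed since $N_{k-1}^{152}\le N_k$. Put
\[
\phi=\phi_0+\sum_{k\ge k_0}\iota_{k*}\psi_k^0,\qquad\phi_K^s=\phi_0+\sum_{k_0\le k<K}\iota_{k*}\psi_k^0+\iota_{K*}\psi_K^s.
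\]
By \eqref{weight}, $\|\phi-\phi_0\|_{H_a}\lesssim\theta^{k_0/2}$, so the data $\phi$ obtained in this way are dense. Also $\phi_K^s\to\phi$ in $H_a$ as $K\to\infty$, uniformly for $|s|\le1$.

Let $u_K^s$ be the smooth solution of \eqref{forced} with $F=0$ and datum $\phi_K^s$. Starting from $u^K=u_K^s$, we apply Proposition \ref{glue} for $k=K,K-1,\dots,k_0-1$. This gives
\begin{equation}\label{peel}
u^k=u^{k-1}+\iota_{k*}v^k+e^k,
\end{equation}
where $u^{k-1}$ is driven by the force $J_1(v^k)$ at $\iota_k\pp_1$. Since $\|u^{k-1}\|_{H^1}\lesssim N_k$, its coefficients on $|\xi|\ge N_k^{139}$ are $O(N_k^{-2})$ in $\ell^2$. Evaluating \eqref{peel} at $\iota_k\pp_2$ and using \eqref{couple}, we obtain \eqref{chain}. Thus the $v^k$ form a chain with seed $s$.

We next show that the family $\{u_K^s\}$ is precompact in $\mathcal X$. By Lemma \ref{ports} and \eqref{rect},
\[
\|\iota_{k*}v^k\|_{Y([0,T])}\lesssim r_k+L_kr_k^3\lesssim\la_kr_k.
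\]
So its $Y_a$ norm is $O(\theta^{k/2})$ by \eqref{weight}. Splitting $e^k$ at the frequency $N_k^{200}$ gives $\|e^k\|_{Y_a}\lesssim N_k^{-1}$. Moreover the $Y_a$ norm controls the $\mathcal X$ norm, because $\|Q_ju\|_{L^4}\lesssim2^{j/4}\|Q_ju\|_Y$. Hence
\[
\|u_K^s-u^j\|_{\mathcal X}\lesssim\theta^{j/2}\qquad(k_0\le j\le K).
\]
For fixed $j$, Lemma \ref{apriori} shows that $u^j$ is bounded in $L^\infty_tH^1$ and $\partial_tu^j$ in $L^\infty_tH^{-1}$, uniformly in $K$ and $s$. So $u^j$ stays in a compact subset of $C([0,T];H^{1/2})\subset\mathcal X$. Precompactness follows.

Given $T'$, fix $k\ge k_0$ with $t_k<T'$. For $u\in\mathcal X$ with coefficients $c$, let
\[
\ell(u)=\re\Big(\frac{e^{-i\chi_k}}{r_kb(0)}\sum_{\xi}c(t_k,\iota_k\xi)B_{N_k}(\xi)\Big),
\]
where $B_{N_k}$ is regarded as a sequence. This is a continuous functional. For $j>k$, the spectrum of $\iota_{j*}v^j$ misses the image of the $k$th core. So \eqref{peel} gives
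\[
\ell(u_K^s)=\re\big(y_k(0)/b(0)\big)+O(r_k^{-1}N_k^{-1})\qquad(K\ge k).
\]
By Proposition \ref{sign}, $\ell(u_K^{1})\ge\frac14$ and $\ell(u_K^{-1})\le-\frac14$.

For fixed $K$, the solution $u_K^s$ depends continuously on $s$. Hence for every $l\in[-\frac14,\frac14]$ there are seeds $s(K)$ with $\ell(u_K^{s(K)})=l$. A subsequence of these solutions converges in $\mathcal X$ to some $u_l$ with $u_l(0)=\phi$ and $\ell(u_l)=l$. The functions $e^{-2it\|\phi\|^2}u_l$ belong to $\mathcal S(\phi)$, and they are pairwise different at time $t_k$. This proves the theorem for $\mu=1$.

For $\mu=-1$, Section 6 holds with $\cN,\cR,J_j$ replaced by their negatives, since the energy is coercive for small mass. Complex conjugation turns the resulting chains into those of Section 7. It therefore suffices to use the data $\overline{\psi_k^s}$, to replace $c$ by $\bar c$ in $\ell$, and to conjugate the final phase factor.
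\end{proof}

\begin{thebibliography}{00}

\bibitem{bo} J. Bourgain, {\it Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{bg} H. Brezis and T. Gallou\"et, {\it Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. \textbf{4} (1980), 677--681.

\bibitem{ch} M. Christ, {\it Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{cp} M. P. Coiculescu and S. Palasek, {\it Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, {\it Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

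\bibitem{fgh} E. Faou, P. Germain and Z. Hani, {\it The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{29} (2016), 915--982.

\bibitem{ght} P. Germain, Z. Hani and L. Thomann, {\it On the continuous resonant equation for NLS. I. Deterministic analysis}, J. Math. Pures Appl. \textbf{105} (2016), 131--163.

\bibitem{hhk} M. Hadac, S. Herr and H. Koch, {\it Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

\bibitem{hk1} S. Herr and B. Kwak, {\it Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, Forum Math. Pi \textbf{12} (2024), e14.

\bibitem{hk2} \bysame, {\it Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2502.17073.

\bibitem{htt} S. Herr, D. Tataru and N. Tzvetkov, {\it Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. \textbf{159} (2011), 329--349.

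\bibitem{ki} N. Kishimoto, {\it Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. \textbf{142} (2014), 2649--2660.

\bibitem{lo} E. N. Lorenz, {\it The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969), 289--307.

\end{thebibliography}
\end{document}
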